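\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Prob}{\mathbf P}
\newcommand{\F}{\mathscr F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Log}{\log_{(4)}}

\title[The endpoint Serrin criterion with transport noise]{The endpoint Serrin criterion for the Navier--Stokes equations with transport noise}
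\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional periodic Navier--Stokes equations with transport noise of arbitrary size. The noise coefficients are only measurable in $(t,\omega)$ and H\"older continuous in space. We prove that, almost surely, a solution cannot blow up while its $L^3$-norm stays bounded. This extends the Escauriaza--Seregin--\v Sver\'ak theorem to the stochastic equations. The result is quantitative: along a sequence of times tending to the blow-up time, the $L^3$-norm exceeds a power of a fourfold logarithm. We also show that every blow-up generates a nonzero bounded ancient solution of the deterministic equations. The proofs rest on freezing the noise coefficients at all small scales simultaneously, with errors controlled by stochastic maximal regularity.
\end{abstract}

\maketitle

\section{Introduction}

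We study blow-up for the stochastic Navier--Stokes equations on the torus $\T^3=\R^3/\mathbb Z^3$:
\begin{equation}\label{eq:intro}
\begin{cases}
\dd u=\big[\Delta u-\nabla P-(u\cdot\nabla)u\big]\,\dd t+\sum_{n\ge1}\big[(b_n\cdot\nabla)u-\nabla\widetilde P_n\big]\circ\dd w^n_t,\\
\nabla\cdot u=0,\qquad u(0)=u_0.
\end{cases}
\end{equation}
The unknowns are the velocity $u$ and the pressures $P,\widetilde P_n$. The $w^n$ are independent Brownian motions, and the vector fields $b_n$ model the small scales of a turbulent flow \cite{BCF,MR}. For regular data there is a unique continuous solution up to a stopping time $\sigma$, and its supremum norm is unbounded on $[0,\sigma)$ if $\sigma<\infty$. We ask whether $\sigma$ can be finite while the scaling invariant norm $\|u(t)\|_{L^3}$ remains bounded. We show that it cannot.

Without noise this is the theorem of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}. It is the endpoint $(p,r)=(\infty,3)$ of the Ladyzhenskaya--Prodi--Serrin condition $u\in L^p_tL^r_x$, $\frac2p+\frac3r=1$, and it is much deeper than the cases $r>3$. Refinements were given in \cite{GKP,Phuc,Ser}. Tao \cite{Tao} made the theorem quantitative and obtained a triple logarithmic blow-up rate; see also \cite{BP}.

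For \eqref{eq:intro}, the closest earlier work is that of Agresti and Veraar \cite{AVNS}. They prove local well-posedness in critical spaces, and Serrin type criteria in scaling invariant norms with a \emph{finite} integrability exponent in time. In a critical space, the underlying abstract theory requires more than boundedness in time (see the survey \cite{AVsurvey}). Other recent work concerns the size of the set of singular times \cite{Adim} and the suppression of blow-up by suitably chosen noise \cite{Aabs,FL}. To our knowledge, the endpoint criterion has remained open when the $b_n$ depend on $x$, even if they are smooth.

There are two obstacles. First, the deterministic proofs use Carleman inequalities, which carry information backwards from the singularity, whereas stochastic integrals run forwards. Second, transport noise scales like the Laplacian, so it does not disappear when one zooms in. One can remove smooth noise with a stochastic flow, as is done for scalar equations in \cite{ASV}. However, the resulting coefficients are only H\"older continuous in time, which is not enough for the usual Carleman inequalities.

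Our starting point is the method of Agresti and Veraar \cite{AV} for linear systems on the torus. They freeze the coefficients on small balls, treat the oscillation as a small perturbation of top order, and absorb the commutators on short time intervals. We apply this method to the nonlinear equation, with balls and time intervals that shrink as the solution grows. Until $|u|$ first reaches the level $N$, we freeze $b$ on balls of radius comparable to $N^{-1/2}$. The frozen noise is a random translation and can be removed, as in \cite{Kry}. What remains is the deterministic equation with an error whose relative size is a negative power of $N$, in a moment of high order. Consequently the Borel--Cantelli lemma controls the errors on all balls and time intervals at once. The time and place of the blow-up can then be chosen path by path, and the deterministic theory becomes available. The rescaling at the running maximum is that of Koch, Nadirashvili, Seregin and \v Sver\'ak \cite{KNSS}. Tao's estimate is used as a black box.

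We end the introduction with a simplified form of the main results. The It\^o form of \eqref{eq:intro} and the construction of $(u,\sigma)$ are given in Subsection \ref{ss:ass}. We write $\Log=\log\log\log\log$.

\begin{assumption}\label{ass:b}
The fields $b_n:\R_+\times\Omega\times\T^3\to\R^3$, $n\ge1$, are jointly measurable with respect to the progressive $\sigma$-algebra and the Borel $\sigma$-algebra of $\T^3$, and $\nabla\cdot b_n=0$. There are $\gamma\in(0,\frac12]$ and $C_b<\infty$ such that
\[
\|(b_n(t,\omega,\cdot))_{n\ge1}\|_{C^\gamma(\T^3;\ell^2)}\le C_b\qquad\text{for all }(t,\omega).
\]
\end{assumption}

\begin{theorem}\label{t:intro}
Let Assumption \ref{ass:b} hold and let $u_0\in C^1(\T^3;\R^3)$ be divergence free. Then the maximal solution $(u,\sigma)$ of \eqref{eq:intro} satisfies
\[
\Prob\Big(\sigma<\infty,\ \sup_{t<\sigma}\|u(t)\|_{L^3(\T^3)}<\infty\Big)=0.
\]
More precisely, there is an absolute constant $c>0$ such that, almost surely on $\{\sigma<\infty\}$,
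\begin{equation}\label{eq:rate}
\limsup_{t\uparrow\sigma}\frac{\|u(t)\|_{L^3(\T^3)}}{\big(\Log\frac1{\sigma-t}\big)^{c}}=\infty.
\end{equation}
\end{theorem}

Theorem \ref{t:endpoint} also allows random data, forcing, and additive or multiplicative noise of lower order. Theorem \ref{t:ancient} produces ancient solutions from a blow-up. In this way deterministic Liouville theorems become regularity criteria for \eqref{eq:intro}; see Corollary \ref{c:criteria}.

\section{Preliminaries}

We fix a probability space $(\Omega,\F,\Prob)$ with a filtration $(\F_t)_{t\ge0}$ satisfying the usual conditions, and independent $(\F_t)$-Brownian motions $(w^n)_{n\ge1}$. Repeated indices $j,k\in\{1,2,3\}$ are summed.

\subsection{Function spaces}
We write $H^{s,q}$ and $B^s_{q,q}$ for the Bessel potential and Besov spaces of vector fields on $\T^3$, and $\|\cdot\|_q$ for the $L^q$-norm. The Helmholtz projection is $\PP=I-\QQ$, where $\QQ=\nabla\Delta^{-1}\nabla\cdot$. On the torus $\Delta^{-1}$ annihilates constants. For an interval $I$ and progressively measurable $\Phi$ and $\Gamma=(\Gamma_n)_{n\ge1}$, put
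\[
\|(\Phi,\Gamma)\|_{I}=\|\Phi\|_{L^q(\Omega\times I;H^{-1,q})}+\|\Gamma\|_{L^q(\Omega\times I;L^q(\T^3;\ell^2))}.
\]

Let $q\in[2,\infty)$, $y\in\T^3$ and $\delta\in(0,\frac1{10}]$. A \emph{cut-off at $(y,\delta)$} is a smooth function $\chi$ which equals $1$ on $B(y,3\delta)$, is supported in $B(y,4\delta)$, and satisfies $|\nabla^i\chi|\le C\delta^{-i}$ for $i=0,1,2$. We have $L^{q_*}\hookrightarrow H^{-1,q}$ for $\frac1{q_*}=\frac1q+\frac13$. Hence H\"older's inequality gives
\begin{equation}\label{eq:small-support}
\|\phi\|_{H^{-1,q}}\le C\delta\|\phi\|_q\qquad\text{if }\operatorname{supp}\phi\subseteq B(y,4\delta).
\end{equation}
Since $\chi\partial_j\phi=\partial_j(\chi\phi)-\phi\,\partial_j\chi$, it follows that
\begin{equation}\label{eq:cutoff}
\|\chi\,\partial_j\phi\|_{H^{-1,q}}\le C\|\phi\|_{L^q(B(y,4\delta))},\qquad
\|\chi\Phi\|_{H^{-1,q}}\le C\|\Phi\|_{H^{-1,q}},
\end{equation}
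with $C$ independent of $y$ and $\delta$. For the second bound, write $\Phi=\phi_0+\partial_j\phi_j$ with $\|\phi_i\|_q\le C\|\Phi\|_{H^{-1,q}}$.

\subsection{Stochastic maximal regularity}
For $b$ as in Assumption \ref{ass:b}, set
\[
a^{jk}=\delta_{jk}+\frac12\sum_{n\ge1}b_n^jb_n^k .
\]
The next statement combines \cite[Theorem 5.2]{AV}, for smoothness index $-1$ and equal exponents in time and space, with the perturbation theorem \cite[Theorem 3.2]{AV}.

\begin{theorem}[\cite{AV}]\label{t:AV}
Let Assumption \ref{ass:b} hold, $q\in[2,\infty)$ and $T<\infty$. Let $\A_0:H^{1,q}\to H^{-1,q}$ and $\B_0:H^{1,q}\to L^q(\T^3;\ell^2)$ be linear operators which depend on $(t,\omega)$ in a strongly progressively measurable way. Suppose that for each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $(t,\omega)$ and $v\in H^{1,q}$,
\begin{equation}\label{eq:lower}
\|\A_0v\|_{H^{-1,q}}+\|\B_0v\|_{L^q(\ell^2)}\le\varepsilon\|v\|_{H^{1,q}}+C_\varepsilon\|v\|_{H^{-1,q}}.
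\end{equation}
Let $v_0$ be $\F_0$-measurable and assume
\[
\mathcal J:=\|v_0\|_{L^q(\Omega;B^{1-2/q}_{q,q})}+\|(\Phi,\Gamma)\|_{(0,T)}<\infty.
\]
Then the system
\begin{equation}\label{eq:linear}
\dd v=\big[\partial_j(a^{jk}\partial_kv)+\A_0v+\Phi\big]\dd t+\sum_{n\ge1}\big[(b_n\cdot\nabla)v+\B_{0,n}v+\Gamma_n\big]\dd w^n,\qquad v(0)=v_0,
\end{equation}
has a unique solution in $L^q(\Omega\times(0,T);H^{1,q})$, and its norm in this space is at most $C\mathcal J$. If $q>6$, then also
\begin{equation}\label{eq:holder}
\|v\|_{L^q(\Omega;C^{1/2-3/q}([0,T];C(\T^3)))}\le C\mathcal J.
\end{equation}
\end{theorem}

Estimate \eqref{eq:holder} is the bound of \cite{AV} in $L^q(\Omega;H^{\theta,q}(0,T;H^{1-2\theta,q}))$ with $\theta=\frac12-\frac2q$, followed by Sobolev embedding in time and space.

We also need the case $b=0$, $\A_0=0$, $\B_0=0$. Let $q>6$, $s\le T$ and $h\le1$, and let
\[
\dd Z=(\Delta Z+\Phi)\,\dd t+\sum_{n\ge1}\Gamma_n\,\dd w^n,\qquad Z(s)=0.
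\]
Extend the data by zero outside $(s,s+h)$ and apply \eqref{eq:holder} on $[0,T+1]$. This gives
\begin{equation}\label{eq:heat}
\Big\|\sup_{[s,s+h]\times\T^3}|Z|\Big\|_{L^q(\Omega)}\le Ch^{\frac12-\frac3q}\|(\Phi,\Gamma)\|_{(s,s+h)},
\end{equation}
where $C$ does not depend on $s$ or $h$.

\subsection{The deterministic equations}
Let $G_t$ and $K_t$ be the kernels on $\R^3$ of $e^{t\Delta}$ and $e^{t\Delta}\PP\nabla\cdot$. The classical bounds for the Oseen kernel (see \cite{KNSS,LR}) are
\begin{equation}\label{eq:oseen}
|\partial_t^m\nabla^iK_t(x)|\le C(\sqrt t+|x|)^{-4-i-2m},\qquad i,m\in\{0,1\}.
\end{equation}
For a bounded continuous field $U$ on $[s,s+L]\times\R^3$, we define its \emph{defect} by
\[
\E_s[U](t)=U(t)-G_{t-s}*U(s)+\int_s^tK_{t-r}*(U\otimes U)(r)\,\dd r.
\]
A divergence free $U$ is a \emph{mild solution} of the Navier--Stokes equations if $\E_s[U]=0$. A \emph{bounded ancient solution} is a bounded continuous divergence free field on $(-\infty,0]\times\R^3$ such that $\E_s[U]=0$ for a sequence of times $s\to-\infty$. Since $G_t$ and $K_t$ are integrable, they act on periodic fields as the corresponding operators on the torus.

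From \eqref{eq:oseen} we get
\[
\|K_t(\cdot+z)-K_t\|_1\le C|z|^{1/2}t^{-3/4},\qquad \|K_{t+h}-K_t\|_1\le Ch^{1/4}t^{-3/4}.
\]
Therefore, if $|U|\le1$ and $L\ge1$, the field $W=U-\E_s[U]$ satisfies
\begin{equation}\label{eq:equi}
|W(t,x)-W(t',x')|\le CL^{1/4}\big(|x-x'|^{1/2}+|t-t'|^{1/4}\big),\qquad t,t'\in[s+1,s+L].
\end{equation}

In the next result, a solution is called \emph{classical} if it is smooth and all derivatives of the velocity and the pressure lie in $L^\infty_tL^2_x$.

\begin{theorem}[{\cite[Theorem 1.2]{Tao}}]\label{t:Tao}
There is an absolute constant $C_*$ with the following property. If $V$ is a classical solution of the Navier--Stokes equations on $[0,T]\times\R^3$ and $\sup_t\|V(t)\|_3\le A$ with $A\ge2$, then
\[
\|V(t)\|_\infty\le\exp\exp\exp(A^{C_*})\,t^{-1/2},\qquad t\in(0,T].
\]
\end{theorem}

The following Liouville theorem is used only in Corollary \ref{c:criteria}(2). It involves the Lorentz spaces $L^{3,\kappa}$.

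\begin{theorem}[{\cite[Theorem 4.1]{AB}}]\label{t:AB}
Let $\kappa\in[3,\infty)$. A bounded ancient solution with $\sup_{t\le0}\|U(t)\|_{L^{3,\kappa}(\R^3)}<\infty$ vanishes identically.
\end{theorem}

The theorem in \cite{AB} is more general. It applies when $U$ is bounded in $L^{3,\infty}$ and $\lambda U(0,\lambda\,\cdot)\to0$ in distributions as $\lambda\to\infty$. The latter holds if $U(0)\in L^{3,\kappa}$, because $C_c^\infty$ is dense in that space.

\section{The pressure as a perturbation}

The It\^o--Stratonovich correction in \eqref{eq:intro} is the operator
\[
\LL v=\frac12\sum_{n\ge1}\PP\,\partial_j\big(b_n^j\,\PP[(b_n\cdot\nabla)v]\big).
\]
For divergence free $v\in H^{1,2}$, integration by parts gives the coercivity identity
\begin{equation}\label{eq:coercive}
2\langle\Delta v+\LL v,v\rangle+\sum_{n\ge1}\|\PP[(b_n\cdot\nabla)v]\|_2^2=-2\|\nabla v\|_2^2.
\end{equation}
For such $v$ we can also write
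\begin{equation}\label{eq:split}
\Delta v+\LL v=\partial_j(a^{jk}\partial_kv)+\A_0v,\qquad \PP[(b_n\cdot\nabla)v]=(b_n\cdot\nabla)v+\B_{0,n}v.
\end{equation}
Here, for arbitrary $v\in H^{1,2}$,
\begin{equation}\label{eq:A0}
\B_{0,n}v=-\QQ[(b_n\cdot\nabla)\PP v],\qquad
\A_0v=-\partial_j\QQ(a^{jk}\partial_k\PP v)+\frac12\sum_{n\ge1}\PP\,\partial_j(b_n^j\,\B_{0,n}v).
\end{equation}
We first check that these nonlocal terms are of lower order, with an explicit rate.

\begin{lemma}\label{l:commutator}
Let Assumption \ref{ass:b} hold and $q\in[2,\infty)$. For all $\delta\in(0,1)$ and $v\in H^{1,q}$,
\[
\|\A_0v\|_{H^{-1,q}}+\|\B_0v\|_{L^q(\ell^2)}\le C\big(\delta^\gamma\|\nabla v\|_q+\delta^{\gamma-2}\|v\|_q\big),
\]
where $C$ depends only on $q,\gamma,C_b$. In particular, \eqref{eq:lower} holds.
\end{lemma}

\begin{proof}
Since $\PP$ is bounded on $L^q$ and commutes with derivatives, we may assume $\nabla\cdot v=0$. By \eqref{eq:A0}, it is enough to estimate $\QQ(c\,\partial_kv)$ in $L^q(\ell^2)$ for $c\in C^\gamma(\T^3;\ell^2)$ of norm one.

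Let $c_\delta$ be a mollification of $c$ at scale $\delta$. Then
\[
|c-c_\delta|\le C\delta^\gamma,\qquad |\nabla c_\delta|+|\nabla^2c_\delta|\le C\delta^{\gamma-2}.
\]
Because $\nabla\cdot v=0$, we have $\nabla\cdot(c_\delta\partial_kv)=\partial_k(\nabla c_\delta\cdot v)-(\partial_k\nabla c_\delta)\cdot v$. Hence
\[
\QQ(c\,\partial_kv)=\QQ\big((c-c_\delta)\partial_kv\big)+\nabla\Delta^{-1}\partial_k(\nabla c_\delta\cdot v)-\nabla\Delta^{-1}\big((\partial_k\nabla c_\delta)\cdot v\big).
\]
The operators $\QQ$, $\nabla\Delta^{-1}\partial_k$ and $\nabla\Delta^{-1}$ are bounded on $L^q(\T^3;\ell^2)$, which proves the estimate. Finally, \eqref{eq:lower} follows from $\|v\|_q\le C\|v\|_{H^{1,q}}^{1/2}\|v\|_{H^{-1,q}}^{1/2}$ and Young's inequality.
\end{proof}

Maximal regularity for the Stokes system with transport noise is due to \cite{AVNS}. We give a short derivation of the version needed here.

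\begin{proposition}\label{p:stokes}
Let Assumption \ref{ass:b} hold and $q\in[12,\infty)$. Let $v_0,\Phi,\Gamma,\mathcal J$ be as in Theorem \ref{t:AV}. Let $v\in L^2(\Omega\times(0,T);H^{1,2})$ be a divergence free solution of
\[
\dd v=[\Delta v+\LL v+\PP\Phi]\,\dd t+\sum_{n\ge1}\PP[(b_n\cdot\nabla)v+\Gamma_n]\,\dd w^n,\qquad v(0)=v_0.
\]
Then
\[
\|v\|_{L^q(\Omega\times(0,T);H^{1,q})}+\|v\|_{L^q(\Omega;C^{1/4}([0,T];C(\T^3)))}\le C\mathcal J.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:split}, $v$ solves \eqref{eq:linear} with the operators \eqref{eq:A0} and the data $(\PP\Phi,\PP\Gamma)$. By Lemma \ref{l:commutator}, Theorem \ref{t:AV} applies to this system with both exponents $2$ and $q$. The exponent $q$ gives a solution that satisfies the stated estimate. Uniqueness for the exponent $2$ shows that this solution is $v$.
\end{proof}

\section{Approximate mild solutions}

This section is deterministic, and its constants are absolute. We extend Theorem \ref{t:Tao} to bounded fields that solve the equations only approximately, and only on a large ball $B_R=B(0,R)\subseteq\R^3$. Cutting off in a shell selected by the pigeonhole principle is a standard device; related arguments appear in \cite{BP,Tao}.

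\begin{proposition}\label{p:approx}
There is an absolute constant $C_0$ with the following property. Let
\[
A\ge2,\qquad L\ge\exp\exp\exp(A^{C_0}),\qquad R\ge e^{C_0L}.
\]
Let $U:[0,L]\times\R^3\to\R^3$ be continuous, with $|U|\le1$ and $\nabla\cdot U(0)=0$. Suppose that
\[
\|U(t)\|_{L^3(B_R)}\le A,\qquad\|\E_0[U](t)\|_{L^\infty(B_R)}\le R^{-1},\qquad t\in[0,L].
\]
Then $|U(L,0)|\le\frac12$.
\end{proposition}

\begin{proof}
We take $C_0$ large, so that $A\le L$ and $L$ exceeds any given absolute constant.

\emph{Step 1: Cutting off.}
Let $J=\lfloor R^{1/4}\rfloor$ and $\rho=2J^3$, so that $\rho\le2R/J\le R/2$. The $J$ shells $\{iJ^2\le|x|<(i+1)J^2\}$, $1\le i\le J$, are disjoint subsets of $B_\rho$. Hence one of them, say $S$, satisfies
\begin{equation}\label{eq:shell}
\int_0^L\int_S|U|^3\,\dd x\,\dd t\le LA^3/J.
\end{equation}
Let $\phi$ be the continuous radial function that is $1$ on the ball enclosed by $S$, affine in $|x|$ on $S$, and $0$ beyond $S$. Then $|\nabla\phi|\le J^{-2}\one_S$ and $|\phi(x)-\phi(z)|\le J^{-1}|x-z|^{1/2}$.

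Put $Y=\phi U$. We claim that, for $t\in[0,L]$,
\begin{equation}\label{eq:defectY}
\|\E_0[Y](t)\|_3\le CL^2J^{-1/3},\qquad\|\E_0[Y](t)\|_6\le CL^2J^{-1/6}.
\end{equation}
With the notation $[\phi,H]F=\phi\,(H*F)-H*(\phi F)$, we have
\begin{align*}
\E_0[Y](t)=\phi\,\E_0[U](t)+[\phi,G_t]U(0)&-\int_0^t[\phi,K_{t-r}](U\otimes U)(r)\,\dd r\\
&-\int_0^tK_{t-r}*\big((\phi-\phi^2)\,U\otimes U\big)(r)\,\dd r.
\end{align*}
The first term has $L^3$-norm at most $C\rho/R\le C/J$.

For the commutators, let $|F|\le1$ and $\|F\|_{L^3(B_R)}\le A$. Split $F$ into its parts inside and outside $B_R$. Young's inequality for the first part, and $\operatorname{supp}\phi\subseteq\overline{B_\rho}$ for the second, give
\[
\|[\phi,H]F\|_3\le\frac AJ\int_{\R^3}|x|^{1/2}|H(x)|\,\dd x+C\rho\int_{|x|\ge R/2}|H(x)|\,\dd x.
\]
For $H=G_t$ the right-hand side is at most $C(At^{1/4}+t^{1/2})/J$. For $H=K_t$ it is at most $C(At^{-1/4}+1)/J$, by \eqref{eq:oseen}.

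The function $\phi-\phi^2$ vanishes outside $S$. By H\"older's inequality and \eqref{eq:shell}, the last term therefore has $L^3$-norm at most
\[
C\int_0^t(t-r)^{-1/2}\|U(r)\|_{L^3(S)}\,\dd r\le CL^{1/2}AJ^{-1/3}.
\]
This proves the first bound in \eqref{eq:defectY}. Since $|Y|\le1$, we also have $\|\E_0[Y](t)\|_\infty\le CL^{1/2}$. The second bound follows by interpolation.

\emph{Step 2: An exact solution close to $Y$.}
Let $V_0=\PP Y(0)\in L^2\cap L^6$. Since $\nabla\cdot U(0)=0$,
\[
D_0:=V_0-Y(0)=-\QQ Y(0)=-\nabla\Delta^{-1}(\nabla\phi\cdot U(0)).
\]
Thus $\|D_0\|_3\le CA$. By Sobolev's inequality and $|S|\le CJ^8$,
\begin{equation}\label{eq:D0}
\|D_0\|_6\le C\|\nabla\phi\cdot U(0)\|_2\le CJ^{-2}|S|^{1/6}A\le CAJ^{-2/3}.
\end{equation}
Let $V\in C([0,T_*);L^2\cap L^6)$ be the maximal mild solution with $V(0)=V_0$. By the standard subcritical theory \cite{LR}, $V$ is classical on compact subintervals of $(0,T_*)$, and $\|V(t)\|_6$ is unbounded if $T_*<\infty$. The difference $D=V-Y$ satisfies
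\begin{equation}\label{eq:D}
D(t)=G_t*D_0-\E_0[Y](t)-\int_0^tK_{t-r}*(Y\otimes D+D\otimes Y+D\otimes D)(r)\,\dd r.
\end{equation}
Convolution with $K_t$ has norm at most $Ct^{-1/2}$ on $L^6$, and at most $Ct^{-3/4}$ from $L^3$ to $L^6$. As long as $t\le L$ and $\|D\|_6\le1$, it follows from \eqref{eq:defectY} and \eqref{eq:D0} that
\[
\|D(t)\|_6\le CL^2J^{-1/6}+C\int_0^t\big[(t-r)^{-1/2}+(t-r)^{-3/4}\big]\|D(r)\|_6\,\dd r.
\]
Choose $C_1$ such that $C\int_0^\infty(r^{-1/2}+r^{-3/4})e^{-C_1r}\,\dd r\le\frac12$. Then
\[
\|D(t)\|_6\le2CL^2J^{-1/6}e^{C_1t}.
\]
Since $J\ge\frac12e^{C_0L/4}$, the right-hand side is at most $L^{-2}$ when $C_0$ is large. By continuity, $T_*>L$ and
\begin{equation}\label{eq:Dsmall}
\sup_{t\le L}\|D(t)\|_6\le L^{-2}.
\end{equation}

\emph{Step 3: Conclusion.}
We have $\|Y(t)\|_3\le A$ and $\|Y(t)\|_6\le A^{1/2}$. Taking $L^3$-norms in \eqref{eq:D} gives
\[
\|D(t)\|_3\le CA+CL^2J^{-1/3}+CL^{1/2}\big(A^{1/2}L^{-2}+L^{-4}\big)\le CA.
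\]
Hence $\sup_{t\le L}\|V(t)\|_3\le CA$. For large $C_0$, Theorem \ref{t:Tao} on $[L/2,L]$ yields
\[
\|V(L)\|_\infty\le\exp\exp\exp\big((CA)^{C_*}\big)\,(L/2)^{-1/2}\le L^{-1/4}.
\]
On $B_{1/L}$ we have $U=Y=V-D$. By \eqref{eq:equi} and the bound on $\E_0[U]$, the oscillation of $U(L)$ on this ball is at most $CL^{-1/4}+2/R$. We average over the ball and use \eqref{eq:Dsmall} to obtain
\[
|U(L,0)|\le CL^{-1/4}+2/R+\|V(L)\|_\infty+CL^{1/2}\|D(L)\|_6\le\tfrac12.\qedhere
\]
\end{proof}

\section{Main results}

\subsection{Assumptions}\label{ss:ass}
We consider the It\^o equation
\begin{equation}\label{eq:SNS}
\left\{
\begin{aligned}
\dd u&=\big[\Delta u+\LL u-\PP\nabla\cdot(u\otimes u)+\PP f(u)\big]\dd t+\sum_{n\ge1}\PP\big[(b_n\cdot\nabla)u+g_n(u)\big]\dd w^n,\\
u(0)&=u_0.
\end{aligned}
\right.
\end{equation}
For $f=g=0$ this is the meaning we give to \eqref{eq:intro}. Any positive viscosity can be normalized to $1$ by rescaling time and velocity. From now on we fix
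\[
\eta=\gamma/10\le\tfrac1{20},\qquad q=6/\eta,
\]
and $N$ ranges over the powers of $2$.

\begin{assumption}\label{ass:main}
Assumption \ref{ass:b} holds, and so do the following conditions.
\begin{enumerate}
\item The field $u_0$ is $\F_0$-measurable and divergence free, and a.s.\ $u_0\in C^\alpha(\T^3)$ for all $\alpha<1$.
\item The map $(f,g):\R_+\times\Omega\times L^2\to H^{-1,2}\times L^2(\T^3;\ell^2)$ is progressively measurable, and Lipschitz on $L^2$ uniformly in $(t,\omega)$.
\item There is $C$ such that, for all $(t,\omega)$ and $v\in L^\infty$,
\[
\|f(t,v)\|_{H^{-1,q}}+\|g(t,v)\|_{L^q(\ell^2)}\le C(1+\|v\|_\infty).
\]
\end{enumerate}
\end{assumption}

Bounded forcing, bounded additive noise and Lipschitz multiplicative noise are all included.

We now construct the solution. Let $\pi_N$ be the nearest point projection of $\R^3$ onto $\{|z|\le N\}$. In \eqref{eq:SNS}, replace $u$ by $\pi_Nu$ in the three terms $u\otimes u$, $f(u)$ and $g(u)$. By \eqref{eq:coercive} and the variational theory \cite{LiuR}, the truncated equation has a unique global divergence free solution $u_N$.

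All our assertions hold almost surely, so we may work on the events $\{\|u_0\|_{B^{1-2/q}_{q,q}}\le i\}\in\F_0$, $i\in\N$, one at a time. We therefore assume that this norm is bounded. Proposition \ref{p:stokes}, with the truncated terms as data, then gives for each $T<\infty$
\begin{equation}\label{eq:uN}
\|u_N\|_{L^q(\Omega\times(0,T);H^{1,q})}+\|u_N\|_{L^q(\Omega;C^{1/4}([0,T];C(\T^3)))}\le C_TN^2.
\end{equation}
In particular $u_N$ is continuous. Define
\[
\tau_N=\inf\{t\ge0:\|u_N(t)\|_\infty\ge N\},\qquad\sigma=\sup_N\tau_N.
\]
By uniqueness, $u_{2N}=u_N$ on $[0,\tau_N]$. The $u_N$ thus define a solution $u$ of \eqref{eq:SNS} on $[0,\sigma)$. It extends every variational solution with paths that are continuous in $(t,x)$, and we call $(u,\sigma)$ the \emph{maximal solution}. On $\{\sigma<\infty\}$ we have $0<\tau_N<\sigma$ and $\|u(\tau_N)\|_\infty=N$ for all large $N$.

Next we define the rescaled solutions. Fix deterministic sets $\mathcal Y_N\subseteq\T^3$ with at most $CN^{3/2}$ points, such that every point of $\T^3$ lies within distance $N^{-1/2}$ of $\mathcal Y_N$. For $y\in\mathcal Y_N$, the displacement generated by the noise frozen at $y$ is
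\[
\xi^y_t=\sum_{n\ge1}\int_0^tb_n(r,y)\,\dd w^n_r.
\]
On $\{\sigma<\infty\}$ and for large $N$, choose $x_N\in\T^3$ with $|u(\tau_N,x_N)|=N$. Then choose $y_N\in\mathcal Y_N$ within distance $N^{-1/2}$ of $x_N$. These choices need not be measurable. For $t\in[-N^2\tau_N,0]$ and $x\in\R^3$, set
\begin{equation}\label{eq:UN}
U_N(t,x)=\frac1N\,u\Big(\tau_N+\frac t{N^2},\ x_N+\frac xN+\xi^{y_N}_{\tau_N}-\xi^{y_N}_{\tau_N+t/N^2}\Big).
\end{equation}
The field $U_N$ is continuous, divergence free and $N$-periodic in $x$. Moreover $|U_N|\le1=|U_N(0,0)|$.

\subsection{Statements of the main results}
The first theorem contains Theorem \ref{t:intro}.

\begin{theorem}[Quantitative endpoint criterion]\label{t:endpoint}
There is an absolute constant $c>0$ such that the following holds under Assumption \ref{ass:main}. Almost surely on $\{\sigma<\infty\}$,
\begin{equation}\label{eq:level}
\sup_{\tau_N-N^{-2}\log N\le t\le\tau_N}\|u(t)\|_{L^3(\T^3)}\ge(\Log N)^{2c}\qquad\text{for all large }N,
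\end{equation}
and \eqref{eq:rate} holds.
\end{theorem}

The second theorem says that, in the moving frame \eqref{eq:UN}, the noise disappears at a singularity.

\begin{theorem}[Blow-up limits]\label{t:ancient}
Let Assumption \ref{ass:main} hold. Almost surely on $\{\sigma<\infty\}$, every subsequence of $(U_N)$ has a further subsequence that converges locally uniformly on $(-\infty,0]\times\R^3$. The limit $U$ is a bounded ancient solution of the deterministic, unforced Navier--Stokes equations, and $|U|\le1=|U(0,0)|$.
\end{theorem}

\begin{corollary}\label{c:criteria}
Let Assumption \ref{ass:main} hold. Almost surely on $\{\sigma<\infty\}$:
\begin{enumerate}
\item $\|u\|_{L^p(0,\sigma;L^r(\T^3))}=\infty$ for all $r\in[3,\infty]$ and $p$ with $\frac2p+\frac3r=1$;
\item $\sup_{t<\sigma}\|u(t)\|_{L^{3,\kappa}(\T^3)}=\infty$ for all $\kappa\in[3,\infty)$;
\item if $M:=\sup_{t<\sigma}\sqrt{\sigma-t}\,\|u(t)\|_\infty$ is finite, then the deterministic equations have a nonzero bounded ancient solution with $|U(t,x)|\le M|t|^{-1/2}$.
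\end{enumerate}
\end{corollary}

All of these results come from one estimate for the defect of $U_N$.

\begin{lemma}[Freezing lemma]\label{l:freeze}
Let Assumption \ref{ass:main} hold. Almost surely on $\{\sigma<\infty\}$, the following is true for all large $N$. For each integer $m$ with $1\le m\le N^{2\eta}-1$ there is $t_{N,m}\in(-m-1,-m]$ such that
\[
\big|\E_{t_{N,m}}[U_N](t,x)\big|\le N^{-2\eta},\qquad t\in[t_{N,m},0],\quad|x|\le\sqrt N.
\]
\end{lemma}

We postpone the proof of the lemma to Subsection \ref{ss:proof} and deduce the main results from it.

\begin{proof}[Proof of Theorem \ref{t:endpoint}]
Fix $\omega\in\{\sigma<\infty\}$ for which Lemma \ref{l:freeze} holds. Let $C_0$ be the constant of Proposition \ref{p:approx}, and set
\[
m=\lfloor\sqrt{\log N}\rfloor,\qquad L=|t_{N,m}|,\qquad R=N^{2\eta},\qquad A=(\log\log\log m)^{1/C_0}.
\]
For large $N$ we have $A\ge2$, $L\ge m=\exp\exp\exp(A^{C_0})$ and $e^{C_0L}\le R\le\sqrt N$. By the lemma, the defect of $U=U_N(t_{N,m}+\cdot)$ is at most $1/R$ on $[0,L]\times B_R$. On the other hand, $|U(L,0)|=1$. Proposition \ref{p:approx} therefore forces $\|U_N(t)\|_{L^3(B_R)}>A$ for some $t\in[-L,0]$.

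The ball $B_R$ lies in one period cell of $U_N$. The $L^3$-norm is invariant under the scaling and the translation in \eqref{eq:UN}. So there is $t_N\in[\tau_N-LN^{-2},\tau_N]$ with $\|u(t_N)\|_{L^3(\T^3)}>A$. Since $L\le\log N$ and $\log\log\log m\sim\Log N$, this proves \eqref{eq:level} with $c=1/(4C_0)$.

To prove \eqref{eq:rate}, we need a lower bound for $\sigma-t_N$. By \eqref{eq:uN} and the Borel--Cantelli lemma, almost surely for each $T\in\N$,
\[
\|u_N\|_{C^{1/4}([0,T];C(\T^3))}\le N^3\qquad\text{for all large }N.
\]
On $\{\sigma\le T\}$ it follows that
\[
N\le\|u_{2N}(\tau_{2N})-u_{2N}(\tau_N)\|_\infty\le(2N)^3(\tau_{2N}-\tau_N)^{1/4}.
\]
Hence $\sigma-t_N\ge\tau_{2N}-\tau_N\ge N^{-9}$ for large $N$. In particular $\Log\frac1{\sigma-t_N}\le2\Log N$. Since $t_N\to\sigma$ and $\|u(t_N)\|_3\ge(\Log N)^{2c}$, we obtain \eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ancient}]
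Fix $\omega$ as in the previous proof, and fix $m\in\N$. By \eqref{eq:equi}, the fields $U_N-\E_{t_{N,m}}[U_N]$ are uniformly bounded and equicontinuous on $[1-m,0]\times\R^3$. By Lemma \ref{l:freeze}, their difference from $U_N$ tends to zero locally uniformly.

The Arzel\`a--Ascoli theorem and a diagonal argument give a subsequence along which $U_N\to U$ locally uniformly on $(-\infty,0]\times\R^3$. We may also assume that $t_{N,m}\to t_m\in[-m-1,-m]$ for each $m$. The limit is divergence free, and $|U|\le1=|U(0,0)|$.

Since $|U_N|\le1$ and $\|K_t\|_1\le Ct^{-1/2}$, dominated convergence gives $\E_{t_{N,m}}[U_N](t,x)\to\E_{t_m}[U](t,x)$ for $t>t_m$. Hence $\E_{t_m}[U]=0$ for every $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:criteria}]
Let $U$ be a limit given by Theorem \ref{t:ancient}.

(1): The case $r=3$ is contained in Theorem \ref{t:endpoint}. Let $r>3$, so that $p<\infty$, and suppose that the norm is finite. By scaling, for each $m$,
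\[
\|U_N\|_{L^p(-m,0;L^r(B_m))}\le\|u\|_{L^p(\tau_N-mN^{-2},\sigma;L^r(\T^3))}\to0\qquad\text{as }N\to\infty.
\]
Thus $U=0$, which contradicts $|U(0,0)|=1$.

(2): Suppose that the supremum is finite. Scale invariance and the Fatou property of $L^{3,\kappa}$ give $\sup_{t\le0}\|U(t)\|_{L^{3,\kappa}(\R^3)}<\infty$. Theorem \ref{t:AB} yields the same contradiction.

(3): Since $\tau_N<\sigma$, we have
\[
|U_N(t,x)|\le N^{-1}M(\sigma-\tau_N+N^{-2}|t|)^{-1/2}\le M|t|^{-1/2}.
\]
This bound passes to the limit.
\end{proof}

\begin{remark}
The results remain true if $\LL u$ is replaced by $\frac12\sum_n\PP\,\partial_j(b_n^jb_n^k\partial_ku)$. One only has to delete the last sum in \eqref{eq:A0} and to replace the equality in \eqref{eq:coercive} by ``$\le$''. This covers \eqref{eq:intro} with It\^o noise and viscosity $\nu>1$, provided the covariance is isotropic: $\sum_nb_n\otimes b_n=2(\nu-1)I$.
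\end{remark}

\begin{remark}
In two respects the deterministic theory gives more than we prove. First, the rate in \cite{Tao} has three logarithms, while \eqref{eq:rate} has four. The additional one comes from the factor $e^{C_1t}$ in Step 2 of the proof of Proposition \ref{p:approx}. Second, Seregin \cite{Ser} showed that $\|u(t)\|_3\to\infty$ as $t\uparrow\sigma$, and not only along a sequence. We do not obtain this for \eqref{eq:SNS}.
\end{remark}

\subsection{Proof of Lemma \ref{l:freeze}}\label{ss:proof}

\begin{proof}
It suffices to argue on $\{\sigma\le T\}$ for a fixed $T\in\N$. Let $N\ge2^7$ and
\[
\delta=N^{-1/2},\qquad h=N^{-2+2\eta}.
\]
The constants below may depend on $T$ and on the data. They do not depend on $N$, nor on the pair $(s,y)$ chosen in Step 2.

\emph{Step 1: The pressure and the lower order terms are small.}
On $(0,\tau_N\wedge T)$ we have $u=u_N$ and $|u|\le N$. By \eqref{eq:split}, on this interval
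\begin{equation}\label{eq:local-form}
\dd u=\big[\partial_j(a^{jk}\partial_ku)-\PP\nabla\cdot(u\otimes u)+R_0\big]\dd t+\sum_{n\ge1}\big[(b_n\cdot\nabla)u+R_n\big]\dd w^n,
\end{equation}
where $R_0=\A_0u+\PP f(u)$ and $R_n=\B_{0,n}u+\PP g_n(u)$. We set $R_0$ and $R_n$ equal to zero after time $\tau_N\wedge T$. Lemma \ref{l:commutator}, Assumption \ref{ass:main}(3) and \eqref{eq:uN} give
\begin{equation}\label{eq:R}
\|(R_0,(R_n)_{n\ge1})\|_{(0,T)}\le C\big(\delta^\gamma N^2+\delta^{\gamma-2}N+N\big)\le CN^{2-5\eta}.
\end{equation}
Here we used $\gamma/2=5\eta$.

\emph{Step 2: Freezing the noise.}
Fix a deterministic time $s\in N^{-2}\N_0\cap[0,T]$ and a point $y\in\mathcal Y_N$. Put $\beta_n(t)=b_n(t,y)$ and $X_t=\xi^y_t-\xi^y_s$, and define the stopping times
\[
\varrho=\inf\{t\ge s:|X_t|\ge\delta\},\qquad\zeta=\varrho\wedge\tau_N\wedge T\wedge(s+h).
\]
Let $\widetilde u(t,x)=u(t,x-X_t)$. We use the It\^o--Wentzell formula. Since $X$ does not depend on $x$, this is just It\^o's product rule applied to each Fourier coefficient. From \eqref{eq:local-form} we obtain, on $[s,\zeta]$,
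\begin{equation}\label{eq:frozen}
\dd\widetilde u=\big[\Delta\widetilde u-\PP\nabla\cdot(\widetilde u\otimes\widetilde u)+\Phi\big]\dd t+\sum_{n\ge1}\Gamma_n\,\dd w^n,
\end{equation}
where
\begin{align*}
\Phi(t,x)&=\one_{\{s<t\le\zeta\}}\Big[\partial_j(M^{jk}\partial_ku)+R_0-\sum_{n\ge1}(\beta_n\cdot\nabla)R_n\Big](t,x-X_t),\\
\Gamma_n(t,x)&=\one_{\{s<t\le\zeta\}}\big[((b_n-\beta_n)\cdot\nabla)u+R_n\big](t,x-X_t),\\
M^{jk}&=\sum_{n\ge1}\Big(\tfrac12b_n^jb_n^k+\tfrac12\beta_n^j\beta_n^k-\beta_n^jb_n^k\Big).
\end{align*}
The three terms in $M$ come from $a-I$, from the quadratic variation of $X$, and from the covariation of $X$ with $u$. They cancel at $x=y$. Consequently
\begin{equation}\label{eq:osc}
|M(t,x)|+\|(b_n(t,x)-\beta_n(t))_{n\ge1}\|_{\ell^2}\le C\operatorname{dist}(x,y)^\gamma.
\end{equation}

Let $Z=Z^{s,y}$ be the solution on $[s,s+h]$ of
\[
\dd Z=(\Delta Z+\Phi)\,\dd t+\sum_{n\ge1}\Gamma_n\,\dd w^n,\qquad Z(s)=0.
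\]
By \eqref{eq:frozen}, on $[s,\zeta]$ the field $\widetilde u-Z$ solves, path by path, the heat equation with source $-\PP\nabla\cdot(\widetilde u\otimes\widetilde u)$. Regarding all fields as periodic on $\R^3$, we conclude that almost surely
\begin{equation}\label{eq:Z-defect}
\E_s[\widetilde u](t)=Z(t),\qquad s\le t\le\zeta.
\end{equation}

\emph{Step 3: Localization.}
Translations preserve the norms of $L^q$ and $H^{-1,q}$. Thus \eqref{eq:uN} and \eqref{eq:R} give $\|(\Phi,\Gamma)\|_{(s,s+h)}\le CN^2$. Since $3/q=\eta/2$,
\begin{equation}\label{eq:h}
h^{\frac12-\frac3q}=N^{-(1-\eta)^2}\le N^{-1+2\eta}.
\end{equation}
Therefore \eqref{eq:heat} yields the rough bound
\begin{equation}\label{eq:rough}
\Big\|\sup_{[s,s+h]\times\T^3}|Z|\Big\|_{L^q(\Omega)}\le CN^{1+2\eta}.
\end{equation}

We now improve this bound near $y$. Let $\chi$ be a cut-off at $(y,\delta)$. If $x\in B(y,4\delta)$ and $s\le t\le\zeta$, then $x-X_t\in B(y,5\delta)$. By \eqref{eq:cutoff}, \eqref{eq:osc}, \eqref{eq:uN} and \eqref{eq:R},
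\begin{equation}\label{eq:local-data}
\|(\chi\Phi,\chi\Gamma)\|_{(s,s+h)}\le C\delta^\gamma N^2+CN^{2-5\eta}\le CN^{2-5\eta}.
\end{equation}
The product $\chi Z$ solves
\[
\dd(\chi Z)=\big[\Delta(\chi Z)+\chi\Phi-2\partial_j(Z\partial_j\chi)+Z\Delta\chi\big]\dd t+\sum_{n\ge1}\chi\Gamma_n\,\dd w^n.
\]
By \eqref{eq:small-support}, the two commutator terms have $H^{-1,q}$-norm at most $C\delta^{-1}\|Z\|_q$. By \eqref{eq:rough}, their norm in $L^q(\Omega\times(s,s+h);H^{-1,q})$ is then at most $CN^{3/2+2\eta}$. This is at most $CN^{2-5\eta}$, because $7\eta\le\frac12$. A second application of \eqref{eq:heat}, together with \eqref{eq:h} and \eqref{eq:local-data}, gives
\begin{equation}\label{eq:fine}
\Big\|\sup_{[s,s+h]\times B(y,3\delta)}|Z|\Big\|_{L^q(\Omega)}\le CN^{-1+2\eta}N^{2-5\eta}=CN^{1-3\eta}.
\end{equation}

\emph{Step 4: All times and places at once.}
Call the pair $(s,y)$ \emph{good} if
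\[
\varrho>s+h\qquad\text{and}\qquad\sup_{[s,s+h]\times B(y,3\delta)}|Z^{s,y}|\le N^{1-2\eta}.
\]
By the Burkholder--Davis--Gundy inequality, the first condition fails with probability at most
\[
C(h^{1/2}/\delta)^q=CN^{-(1/2-\eta)q}\le CN^{-6}.
\]
By \eqref{eq:fine} and Chebyshev's inequality, the second fails with probability at most $CN^{-\eta q}=CN^{-6}$. At level $N$ there are at most $CN^2\cdot N^{3/2}$ pairs. By the Borel--Cantelli lemma, almost surely all pairs are good for all large $N$. There are only countably many triples $(N,s,y)$, so we may assume that \eqref{eq:Z-defect} holds for all of them.

\emph{Step 5: Conclusion.}
Fix $\omega\in\{\sigma\le T\}$ outside these null sets. Let $N$ be so large that all pairs are good and $\tau_N\ge h$. This is possible because $\tau_N\uparrow\sigma>0$. Given an integer $1\le m\le N^{2\eta}-1$, choose
\[
y=y_N,\qquad s=N^{-2}\big(\lfloor N^2\tau_N\rfloor-m\big),\qquad t_{N,m}=N^2(s-\tau_N).
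\]
Then $t_{N,m}\in(-m-1,-m]$ and $0\le s\le\tau_N\le s+h$. The pair $(s,y)$ is good, so $\zeta=\tau_N$ and $|X_{\tau_N}|\le\delta$. By \eqref{eq:UN},
\[
U_N(t,x)=N^{-1}\widetilde u\big(\tau_N+N^{-2}t,\ x_N+X_{\tau_N}+N^{-1}x\big),\qquad t\in[t_{N,m},0].
\]
The vector $x_N+X_{\tau_N}$ does not depend on $(t,x)$. The defect commutes with such translations and with the Navier--Stokes scaling. Hence \eqref{eq:Z-defect} gives
\[
\E_{t_{N,m}}[U_N](t,x)=N^{-1}Z\big(\tau_N+N^{-2}t,\ x_N+X_{\tau_N}+N^{-1}x\big).
\]
If $|x|\le\sqrt N$, the spatial argument on the right lies within distance $3\delta$ of $y$. Since $(s,y)$ is good, the right-hand side has modulus at most $N^{-2\eta}$.
\end{proof}

\end{document}
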